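\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\var}{var}

\title{Rich Differences and Sumsets of Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a convex set $A$ of $N$ reals has at most
$$N^{o(1)}\left(N^2/r^2+N^5/r^6\right)$$
differences with $r$ or more representations. This improves the classical bound $N^3/r^3$ for $r>N^{2/3+o(1)}$ and is sharp for $r\geq N^{3/4}$. In the latter range it confirms the conjecture that convex sets have nearly minimal additive energy. No higher convexity is assumed. The proof combines Garaev's method with a large sieve argument and the divisor bound.

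As an application we show that $|A+A|\geq N^{23/14-o(1)}$, improving the exponent $8/5$ of Cushman, Demeter and Wu in Erd\H{o}s's convex sumset problem.
\end{abstract}

\section{Introduction}

Let $A=\{a_1<\dots<a_N\}$ be a set of reals. Its \emph{gaps} are the numbers $a_{n+1}-a_n$, and $A$ is \emph{convex} if they form a strictly monotone sequence. A conjecture of Erd\H{o}s, recorded by Hegyv\'ari \cite{Heg}, predicts that the sumset and difference set of a convex set have size $N^{2-o(1)}$. Its second moment form predicts that the additive energy
\[ E(A):=\sum_x r_{A-A}(x)^2 \]
is $N^{2+o(1)}$. Here $r_{A-A}(x)$ counts the pairs $(a,a')\in A^2$ with $a-a'=x$.

\begin{define}
For an integer $1\leq r\leq N$, the set of \emph{$r$-rich differences} of $A$ is
\[ X_r:=\{x:\ r_{A-A}(x)\geq r\}. \]
\end{define}

The energy conjecture is equivalent to the assertion that
\begin{equation}\label{e:conj}
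|X_r|\leq N^{2+o(1)}/r^2\qquad\text{for all } r.
\end{equation}
One cannot ask for more at any value of $r$. In the convex set $\{\log 1,\dots,\log N\}$, the difference $\log(p/q)$ is $r$-rich whenever $p,q\leq N/r$, so that $|X_r|\gg N^2/r^2$.

The basic upper bound is due to Konyagin \cite{Kon}, who used the Szemer\'edi--Trotter theorem, and Garaev \cite{Gar}, whose argument is elementary.

\begin{thm}[Konyagin--Garaev]\label{t:KG}
If $A$ is a convex set of $N$ elements, then $|X_r|\ll N^3/r^3$. Consequently $E(A)\ll N^{5/2}$.
\end{thm}

\begin{notation}
The relations $X\ll Y$ and $X=O(Y)$ mean that $|X|\leq CY$ with $C$ constant. In a proof where a parameter $\delta$ or $\nu$ has been fixed, $C$ may depend on it. We write $X\lesssim Y$ if $X\leq C_\epsilon N^\epsilon Y$ for every $\epsilon>0$.
\end{notation}

Bradshaw, Hanson and Rudnev \cite{BHR} recast Garaev's argument in terms of \emph{lucky pairs}, that is, pairs of nearby representations, and iterated it for sets of higher convexity. We show that lucky pairs give much more even under ordinary convexity.

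\begin{thm}\label{t:rich}
Let $A$ be a convex set of $N$ elements. Then
\[ |X_r|\lesssim \frac{N^2}{r^2}+\frac{N^5}{r^6}. \]
In particular, \eqref{e:conj} holds for $r\geq N^{3/4}$, and the differences with at least $N^{3/4}$ representations contribute $\lesssim N^2$ to $E(A)$.
\end{thm}

To our knowledge, \eqref{e:conj} was not previously known for all convex sets in any range $r\geq N^{1-c}$ with $c>0$.

By Theorem \ref{t:rich}, the $i$th largest value of $r_{A-A}$ is $\lesssim Ni^{-1/2}+N^{5/6}i^{-1/6}$. Summing over $i$ gives the following incidence bound, for which Theorem \ref{t:KG} would give $N|C|^{2/3}$.

\begin{cor}
Let $A$ be a convex set of $N$ elements and let $C$ be any finite set of reals. Then
\[ |\{(a,a')\in A^2:\ a-a'\in C\}|\lesssim N|C|^{1/2}+(N|C|)^{5/6}. \]
\end{cor}

The logarithms show that this is sharp for $|C|\leq N^{1/2}$.

\medskip
We turn to Erd\H{o}s's problem itself. The exponent in the lower bound for $|A+A|$ has risen from the $3/2$ of Elekes, Nathanson and Ruzsa \cite{ENR} through, among others, $14/9$ (Schoen and Shkredov \cite{SS}), $30/19$ (Rudnev and Stevens \cite{RS}) and $46/29$ (Cushman \cite{Cus}). For $2$-convex sets, \cite{BHR} obtained $1.587$. Recently Cushman, Demeter and Wu \cite{CDW} proved an essentially optimal three-fold energy bound for points on convex curves. They deduced that every convex set satisfies
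\[ |A+A|\gtrsim N^{8/5},\qquad |A-A|\gtrsim N^{5/3}. \]
We combine their energy bound with our analysis of rich differences.

\begin{thm}\label{t:sum}
Let $A$ be a convex set of $N$ elements. Then
\[ |A+A|\gtrsim N^{23/14},\qquad 23/14=1.6428\ldots. \]
\end{thm}

This falls short of Erd\H{o}s's conjecture, which remains open, and we do not improve the exponent $5/3$ for differences.

The idea behind Theorem \ref{t:rich} is as follows. A lucky pair for the difference $a_m-a_n$ forces the gaps near $a_m$ and $a_n$ to have a nearly rational ratio. All differences between these two parts of $A$ then lie close to one arithmetic progression. Where the gaps change at a measurable rate, so does the spacing of this progression, and a fixed cluster of rich differences can seldom align with it. The gaps of a convex set can also be nearly constant over long stretches. There the rational approximations are so accurate that they multiply to exact identities, which the divisor bound controls.

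\subsection{Organisation of this paper}
Section \ref{s:prelim} fixes conventions and states the results that we quote. Section \ref{s:methods} develops the tools and states the key estimate, Proposition \ref{p:key}. Section \ref{s:proof} proves that proposition and Theorem \ref{t:rich}. Theorem \ref{t:sum} is proved in Section \ref{s:app}.

\section{Preliminaries and Notation}\label{s:prelim}

Replacing $A$ by $-A$ if necessary, we take the gaps of a convex set to be increasing. Then
\begin{equation}\label{e:mono}
a_{n+h}-a_n\ \text{ is strictly increasing in $n$, for each } h\geq1.
\end{equation}
We call $A$ \emph{normalised} if its gaps lie in $[1,2]$. A normalised convex set has diameter less than $2N$. By \eqref{e:mono}, it satisfies
\begin{equation}\label{e:short}
r_{A-A}(t)\leq |t|\qquad(t\neq0),
\end{equation}
since the representations of $t$ have distinct index differences, each at most $|t|$.

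Representation functions such as $r_{B+B}$ and $r_{2B-2B}=r_{B+B-B-B}$ count ordered tuples. A \emph{dyadic} number is an integer power of $2$. We write $e(x)=e^{2\pi i x}$, and $\|x\|$ is the distance from $x$ to $\Z$.

Besides Theorem \ref{t:KG} and the divisor bound, we quote three results. The first is \cite[Theorem 1.1]{CDW}, applied to a strictly convex function interpolating the set.

\begin{thm}[Cushman--Demeter--Wu]\label{t:CDW}
Let $\{a_1<\dots<a_M\}$ be convex and let $\epsilon>0$. The system
\[ n_1+n_2+n_3=n_4+n_5+n_6,\qquad a_{n_1}+a_{n_2}+a_{n_3}=a_{n_4}+a_{n_5}+a_{n_6} \]
has at most $C_\epsilon M^{3+\epsilon}$ solutions.
\end{thm}

The second is Bochner's form of the M.~Riesz theorem \cite[Theorem 8.7.2]{Rud}. Let $G$ be a discrete, totally ordered abelian group and let $1<p<\infty$. Then the projection onto positive frequencies is bounded on $L^p(\widehat G)$, by a constant depending only on $p$.

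The third is the mean value inequality \cite{MV}: if $U\subset\R$ is finite and $\xi$-separated, then
\begin{equation}\label{e:MV}
\int_0^T\Big|\sum_{u\in U}e(xu)\Big|^2dx\ll (T+\xi^{-1})|U|.
\end{equation}

For $H>0$ and a finite set $Z\subset\R$, we count close pairs by means of
\[ K_H(t):=\max(0,1-|t|/H),\qquad S_H(Z):=\sum_{x,y\in Z,\ x\neq y}K_H(x-y). \]

\begin{lem}\label{l:close}
Let $Z$ be a finite set of diameter less than $2N$.
\begin{enumerate}
\item[(a)] If $H_0\leq H\leq 4N$ and $|Z|H_0\geq16N$, then $S_H(Z)\ll (H/H_0)S_{H_0}(Z)$.
\item[(b)] $S_H(Z)\ll H\sum g^{-1}$, where $g$ runs, with multiplicity, over the gaps of $Z$ that are at most $2H$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Cover $Z$ by at most $8N/H_0$ consecutive intervals of length $H_0/2$, the $i$th containing $m_i$ points. By Cauchy--Schwarz, $\sum m_i^2\geq2|Z|$. Hence
\[ S_{H_0}(Z)\geq\tfrac12\sum m_i(m_i-1)\geq\tfrac14\sum m_i^2. \]
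On the other hand, $S_H(Z)\leq\sum_{|i-i'|\leq 2H/H_0+1}m_im_{i'}\ll (H/H_0)\sum m_i^2$.

(b) Every pair counted lies in an interval $[vH,(v+2)H)$ with $v\in\Z$. If such an interval contains $m\geq2$ points, the reciprocals of its $m-1$ gaps sum to at least $(m-1)^2/(2H)$. Each gap lies in at most two of the intervals.
\end{proof}

\section{Methods}\label{s:methods}

In this section $A=\{a_n\}$ and $B=\{b_m\}$ are convex sets with at most $N$ elements each. The gaps of $A$ lie in $[1,2]$, and those of $B$ lie in $[\lambda,2\lambda]$ for some $\lambda\geq1$. No implied constant depends on $\lambda$. We are also given a finite set $P\subset\R$ and, for each $u\in P$, a set $R_u\subset A\cap(B-u)$.

\begin{define}[Steps]
A \emph{step} of $u\in P$ is a triple $(u,a,a')$ in which $a<a'$ are consecutive elements of $R_u$. Its \emph{length} is $a'-a$. For dyadic $L\geq1$, it is an \emph{$L$-step} if its length lies in $[L,2L)$.
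\end{define}

Short steps are the lucky pairs of \cite{BHR}. We write a step as
\[ a=a_n,\qquad a'=a_{n+h},\qquad a+u=b_m,\qquad a'+u=b_{m+k}, \]
and call the reduced fraction $p/q=h/k$ its \emph{ratio}. An $L$-step satisfies
\begin{equation}\label{e:sizes}
h\leq 2L,\qquad \lambda k\leq 2L,\qquad \lambda/2\leq p/q\leq2\lambda,\qquad L\leq 2N.
\end{equation}
A step is determined by $(n,m)$. Since $a_{n+h}-a_n=b_{m+k}-b_m$, it follows from \eqref{e:mono} that it is also determined by $(n,h,k)$, and by $(m,h,k)$. Hence
\begin{equation}\label{e:triv}
\text{the number of $L$-steps is at most } 4NL^2.
\end{equation}
This is Garaev's count. The following proposition improves it.

\begin{prop}\label{p:key}
Let $2\leq r\leq N$ be real and put $H=N/r$. Suppose that $r\leq|R_u|<2r$ for all $u\in P$. Then for every dyadic $L_0$ with $1\leq L_0\leq32H$, the number of $L_0$-steps is
\[ \lesssim NH+NL_0H^3/r. \]
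\end{prop}

The proof uses four lemmas. Fix $L$ and put
\[ A_i:=A\cap[iL,(i+3)L),\qquad B_j:=B\cap[jL,(j+3)L). \]
The \emph{cell} of an $L$-step $(u,a,a')$ is
\[ (i,j)=(\lfloor a/L\rfloor,\lfloor (a+u)/L\rfloor). \]
Then $a,a'\in A_i$ and $a+u,a'+u\in B_j$, and
\begin{equation}\label{e:ji}
|j-i-u/L|<1.
\end{equation}
Different $L$-steps of the same $u$ have different values of $i$ and different values of $j$.

\begin{lem}\label{l:cells}
For $Q\geq1$, the $L$-steps with $Q\leq q<2Q$ occupy $O(\lambda QN)$ cells. All the $L$-steps together occupy $O(LN)$ cells.
\end{lem}

\begin{proof}
Take two $L$-steps with the same ratio, in cells $(i,j)$ and $(i',j')$ with $i'\geq i+3$. The mean gap of $A$ is larger along the second step. As the ratios agree, so is the mean gap of $B$, which rules out $j'\leq j-3$. Thus a given ratio occurs in at most three cells with a given value of $i+j$.

There are $O(\lambda N/L)$ values of $i+j$ and $O(\lambda Q^2)$ ratios. By \eqref{e:sizes} we may assume that $\lambda Q\leq2L$, and the first claim follows. Summing over dyadic $Q$ gives the second.
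\end{proof}

Let $\var(A_i)$ be the logarithm of the quotient of the largest and smallest gaps of $A_i$, or $0$ if $|A_i|\leq1$. Define $\var(B_j)$ in the same way. The \emph{variation} of the cell $(i,j)$ is $\max(\var(A_i),\var(B_j))$. Splitting the indices into classes modulo $3$ gives
\begin{equation}\label{e:var}
\sum_i\var(A_i)+\sum_j\var(B_j)\leq6\log2.
\end{equation}

We first deal with cells whose variation is extremely small.

\begin{lem}\label{l:flat}
Fix a positive integer $\nu$ and let $N>2\nu$. The number of $L$-steps in cells of variation at most $N^{-2\nu-1}$ is $O(N^{1+1/\nu}L)$.
\end{lem}

\begin{proof}
Form the bipartite graph with an edge $(n,m)$, labelled $(h,k)$, for each such step. Suppose that it has $T$ edges. The largest singular value of its biadjacency matrix is at least $T/N$. So there are at least $(T/N)^{2\nu}$ closed walks of length $2\nu$ starting on the side of $A$.

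Every edge satisfies
\[ \Big|\log\frac{b_{m+1}-b_m}{a_{n+1}-a_n}-\log\frac hk\Big|\leq N^{-2\nu-1}. \]
Given a closed walk with labels $(h_1,k_1),\dots,(h_{2\nu},k_{2\nu})$, put
\[ X=h_1k_2h_3k_4\cdots k_{2\nu},\qquad Y=k_1h_2k_3h_4\cdots h_{2\nu}. \]
The gaps cancel around the walk, so $|\log(X/Y)|<N^{-2\nu}$. As $X$ and $Y$ are positive integers not exceeding $N^{2\nu}$, we get $X=Y$.

There are at most $(2L)^{2\nu}$ choices for the factors of $X$. By the divisor bound there are then $O(N)$ choices for the factors of $Y$. The labels and the starting vertex determine the walk. Hence $(T/N)^{2\nu}\ll N^2L^{2\nu}$.
\end{proof}

In the other cells we use the nearby arithmetic progression.

\begin{lem}\label{l:approx}
Let $0<\eta\leq1/100$. Suppose that the cell $(i,j)$ has variation at most $2\eta$ and contains an $L$-step of ratio $p/q$, where $Q\leq q<2Q$. Let $d$ and $d'$ be the smallest gaps of $A_i$ and $B_j$, and let $\kappa$ be either $q/d$ or $p/d'$. Then $Q/3\leq\kappa\leq3Q$, and for all $a_n,a_{n'}\in A_i$ and $b_m,b_{m'}\in B_j$,
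\begin{equation}\label{e:approx}
\kappa\big((b_{m'}-a_{n'})-(b_m-a_n)\big)=p(m'-m)-q(n'-n)+O(LQ\eta).
\end{equation}
\end{lem}

\begin{proof}
The length of the step lies in both $[hd,e^{2\eta}hd]$ and $[kd',e^{2\eta}kd']$. So $q/d$ and $p/d'$ agree up to a factor $e^{2\eta}$, which gives the bounds on $\kappa$. It also follows that
\[ q(n'-n)=\kappa(a_{n'}-a_n)(1+O(\eta)),\qquad p(m'-m)=\kappa(b_{m'}-b_m)(1+O(\eta)). \]
Both $\kappa(a_{n'}-a_n)$ and $\kappa(b_{m'}-b_m)$ are $O(LQ)$.
\end{proof}

The last lemma limits how often a large part of a fixed set can lie near a progression of spacing $1/\kappa$. Its first half is a variance estimate of the kind used for tube incidences in \cite{GSW}.

\begin{lem}\label{l:sieve}
Let $Q,\ell,\xi,\theta,\beta$ be positive, with $\ell\geq1/Q$, $\beta\leq1$ and $\ell\xi\leq\theta\leq\beta/100$. Let $U$ be a non-empty union of two $1/Q$-separated sets, contained in an interval of length $3\ell$. Let $\mathcal K$ be a multiset in $[0,3Q]$ with $O(1)$ members in any interval of length $\xi$. Suppose that each member $\kappa$ comes with a set $U_\kappa\subset U$ such that
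\[ |U_\kappa|\geq\beta|U|\qquad\text{and}\qquad \|\kappa(u-u')\|\leq\theta\ \text{ for all }u,u'\in U_\kappa. \]
Then
\[ \sum_{\kappa\in\mathcal K}|\{(u,u')\in U_\kappa^2:\ |u-u'|\geq\ell\}|\ll\frac{\theta Q|U|}{\beta\xi}. \]
\end{lem}

\begin{proof}
Translate so that $U\subset[0,3\ell]$, and put $\sigma=\beta/100$. For $x\in\R$ and $y\in\R/\Z$, let $\phi(x,y)$ be the number of $u\in U$ with $\|xu-y\|\leq5\sigma$. Apply Parseval's identity in $y$, and then \eqref{e:MV} to each non-zero Fourier coefficient. This gives
\begin{equation}\label{e:variance}
\int_0^{4Q}\!\!\int_0^1\big(\phi(x,y)-10\sigma|U|\big)^2\,dy\,dx\ll\sigma Q|U|.
\end{equation}

Tile $[0,\infty)\times\R/\Z$ by rectangles $\mathcal R$ of width $\sigma/\ell\leq Q$ and height $1/\lceil1/\sigma\rceil$. For each $\kappa$, choose $u_\kappa\in U_\kappa$ and assign $\kappa$ to the rectangle containing $(\kappa,\kappa u_\kappa)$. Let $U_{\mathcal R}$ be the union of the sets $U_\kappa$ with $\kappa$ assigned to $\mathcal R$.

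If $(x,y)\in\mathcal R$ and $u\in U_{\mathcal R}$, then $\|xu-y\|\leq3\sigma+\theta+\sigma\leq5\sigma$. So whenever $U_{\mathcal R}$ is non-empty, we have $\phi\geq|U_{\mathcal R}|\geq100\sigma|U|$ throughout $\mathcal R$. Each rectangle has area $\gg\sigma^2/\ell$, and \eqref{e:variance} yields
\[ \sum_{\mathcal R}|U_{\mathcal R}|^2\ll \ell Q|U|/\beta. \]

Now fix $\mathcal R$ and $u,u'\in U_{\mathcal R}$ with $|u-u'|\geq\ell$. Across $\mathcal R$, the quantity $\kappa(u-u')$ varies by at most $3\sigma$. The condition $\|\kappa(u-u')\|\leq\theta$ therefore confines $\kappa$ to one interval of length at most $2\theta/\ell$. This interval contains $O(\theta/(\ell\xi))$ members of $\mathcal K$. Multiplying the two bounds completes the proof.
\end{proof}

\section{Proofs of Proposition \ref{p:key} and Theorem \ref{t:rich}}\label{s:proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
Fix $\delta>0$. We prove the bound with a factor $O(N^{2\delta})$, and may take $N$ large in terms of $\delta$. If $H^2>N^{-\delta}r$, then \eqref{e:triv} suffices. So assume that
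\begin{equation}\label{e:range}
H^2\leq N^{-\delta}r.
\end{equation}
In particular $r\geq N^{2/3}$. Put
\[ \nu=\lceil1/\delta\rceil,\qquad \Lambda=(\log N)^4,\qquad M=N^\delta H^3/r. \]

\smallskip\noindent\emph{Types.}
An $L$-step has \emph{type} $(L,Q,\eta)$, with $Q$ and $\eta$ dyadic, if $Q\leq q<2Q$ and its cell has variation in $[\eta,2\eta)$. If the variation is at most $N^{-2\nu-1}$, we instead give it the type $(L,Q,0)$.

The steps of a given $u$ have total length at most $2N$, so at least $r/2$ of them have length at most $8H$. By \eqref{e:var}, applied for each $L$, at least $r/4$ of these lie in cells of variation at most $\Lambda/r$. There are $O(\log^3N)$ types. So we can assign to $u$ a type with
\[ L\leq8H,\qquad \eta\leq\Lambda/r, \]
such that at least $r/\Lambda$ of its steps have that type. Call these steps \emph{marked}.

It suffices to treat the set $P'$ of elements of one type $(L,Q,\eta)$. For any subset of $P'$, the total number of steps is at most $2\Lambda$ times the number of marked steps. If $\eta=0$, Lemma \ref{l:flat} shows that $P'$ has $O(\Lambda N^{1+\delta}H)$ steps in all, and we are done. From now on $\eta>0$.

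Call $u\in P'$ \emph{crowded} if the interval $[vL,(v+1)L)$, $v\in\Z$, that contains it has more than $M$ elements of $P'$. If $L_0\leq L$, then by \eqref{e:ji} each cell at scale $L_0$ contains $O(M)$ steps of uncrowded elements. By Lemma \ref{l:cells}, these elements have $O(NL_0M)$ $L_0$-steps. Taking $L_0=L$ shows that they have $O(\Lambda NLM)$ steps in all, which covers the case $L_0>L$ as well.

It remains to show that the set $P''$ of crowded elements satisfies
\begin{equation}\label{e:goal}
r|P''|\ll\Lambda^2NH.
\end{equation}

\smallskip\noindent\emph{A separated subset.}
In each cell $\cc=(i,j)$ containing a marked step of an element of $P'$, choose one such step, and let $p/q$ be its ratio. In the notation of Lemma \ref{l:approx}, put
\[ \kappa_\cc=\begin{cases} q/d&\text{if }\var(A_i)\geq\eta,\\ p/d'&\text{otherwise.}\end{cases} \]
In the second case $\var(B_j)\geq\eta$. Let $\theta=C_0LQ\eta$ bound the error in \eqref{e:approx}, where $C_0\geq1$ is absolute, and put
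\[ \beta=\frac{L}{\Lambda^2H}. \]
Then $\beta\leq1$. Since $Q\ll H$ and $\eta\leq\Lambda/r$, condition \eqref{e:range} gives $\theta\leq\beta/100$.

Consider the elements of $P'$ in an interval of length $1/Q$. By \eqref{e:ji}, their marked steps lie in $O(N/L)$ cells. Within one cell, \eqref{e:approx} shows that $pm-qn$ takes $O(1)$ values on these steps. Each value fixes $n$ modulo $p$, and then $n$ determines $m$. So the cell contains $O(L/p)=O(L/(\lambda Q))$ of the steps, and there are $O(N/(\lambda Q))$ in all. The interval therefore contains at most
\[ \mu:=\frac{C_1\Lambda H}{\lambda Q} \]
elements of $P'$, for a suitable constant $C_1$.

Form $V$ by taking one element of $P''$ from each interval $[v/Q,(v+1)/Q)$, $v\in\Z$, that meets $P''$. Then $V$ is a union of two $1/Q$-separated sets, and $|V|\geq|P''|/\mu$. As $LQ$ is an integer, every interval $[vL,(v+1)L)$ that meets $V$ contains at least $M/\mu$ of its points.

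Let $V_\cc$ be the set of $u\in V$ with a marked step in $\cc$. An \emph{incidence} is a pair $(u,\cc)$ with $u\in V_\cc$. There are at least $r|V|/\Lambda$ incidences.

\smallskip\noindent\emph{Windows.}
A \emph{window} of scale $\ell$ is an interval $\omega=[v\ell,(v+3)\ell)$ that meets $V$, where $v\in\Z$ and $\ell$ is dyadic with $1/Q\leq\ell\leq L$. Each point lies in $O(\log N)$ windows. By \eqref{e:ji}, a given window meets $V_\cc$ for $O(1)$ cells with any given $i$, and for $O(1)$ cells with any given $j$. In particular it does so for $O(N/L)$ cells.

Say that $\cc$ is \emph{dense} in $\omega$ if $|V_\cc\cap\omega|\geq\beta|V\cap\omega|$. Say that an incidence $(u,\cc)$ is \emph{regular} if $\cc$ is dense in every window containing $u$. The number of irregular incidences is
\[ \ll\frac NL\,\beta\sum_\omega|V\cap\omega|\ll\frac{r|V|\log N}{\Lambda^2}. \]
So at least $r|V|/(2\Lambda)$ incidences are regular.

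Fix a window $\omega$ of scale $\ell$. Sort the cells dense in $\omega$ into $O(\lambda Q)$ families: by the value of $q$ in the first case of the definition of $\kappa_\cc$, and by the value of $p$ in the second.

If $\var(A_i)\geq\eta$ and $i'\geq i+3$, then the smallest gap of $A_{i'}$ is at least $e^\eta$ times that of $A_i$. The same holds for $B$. Hence, within one family, any interval of length $\xi=Q\eta$ contains $\kappa_\cc$ for only $O(1)$ cells. By \eqref{e:approx}, Lemma \ref{l:sieve} applies to the family, with $U=V\cap\omega$ and $U_{\kappa_\cc}=V_\cc\cap\omega$. Summing over families and windows,
\begin{equation}\label{e:pairs}
\sum_\omega\ \sum_{\cc\text{ dense in }\omega}|\{(u,u')\in(V_\cc\cap\omega)^2:\ |u-u'|\geq\ell\}|\ll\frac{\lambda Q^2L|V|\log N}{\beta}.
\end{equation}

Now let $(u,\cc)$ be a regular incidence with $|V_\cc|\geq6$. Density in a window of scale $L$ gives $|V_\cc|\geq\beta M/\mu$. At most three points of $V$ are at distance less than $1/Q$ from $u$. So at least $\beta M/(2\mu)$ elements $u'\in V_\cc$ satisfy $1/Q\leq|u-u'|<2L$. For each of them, take the dyadic $\ell$ with $\ell\leq|u-u'|<2\ell$. Some window of scale $\ell$ contains both points, so the triple $(u,u',\cc)$ is counted in \eqref{e:pairs}.

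The number of regular incidences with $|V_\cc|\geq6$ is therefore
\[ \ll\frac{\lambda Q^2L\mu|V|\log N}{\beta^2M}\ll\Lambda^6\,\frac QL\,\frac{H^3|V|}{M}\ll\Lambda^6N^{-\delta}r|V|. \]
For large $N$, this leaves at least $r|V|/(4\Lambda)$ incidences in cells with $|V_\cc|\leq5$. Lemma \ref{l:cells} now gives $r|V|\ll\Lambda\lambda QN$. Multiplying by $\mu$ proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rich}]
First let $A$ and $B$ be as in Section \ref{s:methods}, and let $P=\{u:r_{B-A}(u)\geq r\}$. We claim that
\begin{equation}\label{e:two}
|P|\lesssim N^2/r^2+N^5/r^6.
\end{equation}
We may assume that $r$ is an integer with $8\leq r\leq N$. Choose each $R_u$ to have exactly $r$ elements, and put $H=N/r$. Every $u$ has at least $r/2$ steps of length at most $8H$. Proposition \ref{p:key}, summed over $L_0\leq8H$, gives $r|P|\lesssim NH+NH^4/r$. This is \eqref{e:two}.

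Now let $A$ be any convex set. Put $g(n)=a_n-a_{n-1}$ for $n\geq2$, and
\[ A^{(j)}=\{a_n:\ 2^j\leq g(n)<2^{j+1}\},\qquad N_j=|A^{(j)}|. \]
Each $A^{(j)}$ is convex, with gaps in $[2^j,2^{j+1}]$.

We may assume that $r\geq2$, and by symmetry it suffices to count positive $u\in X_r$. List the representations $u=a_{m_i}-a_{n_i}$ with $n_1<n_2<\cdots$. For $i\geq2$ we have $g(n_i)\leq g(m_i)\leq u$ and
\[ Ng(n_i)\geq a_{n_i}-a_{n_1}=a_{m_i}-a_{m_1}\geq g(m_i)\geq u/N. \]
So $g(n_i)$ and $g(m_i)$ both lie in $[u/N^2,u]$. It follows that there are $j,j'$ with $0\leq j'-j\ll\log N$ such that $u$ has $\gg r/\log^2N$ representations in $A^{(j')}-A^{(j)}$.

Rescale and apply \eqref{e:two} to each such pair, with $N_j+N_{j'}$ in place of $N$. For $k=2$ and $k=5$, the sum of $(N_j+N_{j'})^k$ over these pairs is $O(N^k\log N)$. The theorem follows.
\end{proof}

\section{Applications to convex sumsets}\label{s:app}

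For $Y\subset A$, write $Y_t=Y\cap(Y-t)$. As in \cite{SS}, we start from the Katz--Koester inclusion \cite{KK}
\[ Y_t+Y\subset(A+A)\cap(A+A-t). \]
As in \cite{CDW}, it produces many solutions of a six-variable equation, which Theorem \ref{t:CDW} bounds from above. The loss comes from repeated sums in $Y_t+Y$, and these are caused by rich differences. We limit the loss by using Proposition \ref{p:key} and by localising to $|t|\leq H$ for suitable scales $H$.

In the four lemmas below, $A$ is a normalised convex set of $N$ elements and $1\leq H\leq4N$. For $Y\subset A$, put
\begin{equation}\label{e:EH}
\mathcal E_H(Y):=\sum_{t\neq0}K_H(t)r_{Y-Y}(t)^2=\sum_uS_H(Y_u).
\end{equation}
By \eqref{e:short}, $\mathcal E_H(Y)\leq2NH^2$.

Let $G$ be the group generated by $A$, with the discrete topology. Norms and integrals on $\widehat G$ refer to Haar probability measure. For $\chi\in\widehat G$, set
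\[ \Psi_Y(\chi):=\sum_{t\neq0}K_H(t)r_{Y-Y}(t)\chi(t),\qquad f_{Y,\chi}(s):=\sum_{y\in Y\cap[s,s+H)}\chi(y). \]
Expanding the square gives
\begin{equation}\label{e:fejer}
\Psi_Y(\chi)+|Y|=\frac1H\int_\R|f_{Y,\chi}(s)|^2ds.
\end{equation}

The first lemma follows the cone projection argument of \cite{CDW}.

\begin{lem}\label{l:L3}
For every $Y\subset A$, we have $\|\Psi_Y\|_3^3\lesssim N^2H^2$.
\end{lem}

\begin{proof}
By \eqref{e:fejer}, $\Psi_Y\geq-N$, so $|\Psi_Y|^3\leq\Psi_Y^3+2N\Psi_Y^2$. Also $\int\Psi_Y^2\leq\mathcal E_H(Y)\leq2NH^2$. It remains to bound $\int\Psi_Y^3$, which is at most the number of solutions of
\begin{equation}\label{e:six}
\sum_{i=1}^3(a_{n_i}-a_{m_i})=0,\qquad 0<|n_i-m_i|\leq H.
\end{equation}

Take two partitions of the indices into consecutive blocks of length $2\lceil H\rceil$, offset from each other by $\lceil H\rceil$. The end blocks may be shorter. Every pair $(n_i,m_i)$ lies in a block of one of the partitions. For a block $I$, define a function on $(\R/\Z)\times\widehat G$ by
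\[ g_I(\alpha,\chi)=\Big|\sum_{n\in I}e(n\alpha)\chi(a_n)\Big|^2-|I|. \]
Theorem \ref{t:CDW} gives $\|g_I\|_3\lesssim H$.

Fix one partition, with $J\ll N/H$ blocks. The frequencies of $g_I$ are the chords $(n-m,a_n-a_m)$ with $n\neq m$ in $I$. By convexity, the slopes of these chords lie in disjoint closed intervals for different $I$. Separate the intervals by slopes that no element of $\Z\times G$ has. Each such slope $s$ totally orders $\Z\times G$, through the map $(h,t)\mapsto t-sh$.

Let $\Pi_I$ be the projection onto the resulting double cone that contains the frequencies of $g_I$. The $\Pi_I$ are mutually orthogonal on $L^2$. Each is a sum of two products of half-plane projections, so by Bochner's theorem it has norm $O_p(1)$ on $L^p$. Hence the map $(F_I)\mapsto\sum\Pi_IF_I$ has norm at most $1$ from $\ell^2(L^2)$ to $L^2$, and norm $O_p(J)$ from $\ell^p(L^p)$ to $L^p$. Riesz--Thorin interpolation with $p$ large gives norm $\lesssim J^{1/3}$ from $\ell^3(L^3)$ to $L^3$. Therefore
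\[ \Big\|\sum_Ig_I\Big\|_3^3\lesssim J\sum_I\|g_I\|_3^3\lesssim J^2H^3\ll N^2H. \]

Let $g$ be the sum of the $g_I$ over both partitions. Its Fourier coefficients are non-negative. So the number of solutions of \eqref{e:six} with a given value of $\sum(n_i-m_i)$ is at most a Fourier coefficient of $g^3$, and hence at most $\|g\|_3^3\lesssim N^2H$. There are $O(H)$ such values.
\end{proof}

Next we restrict only one of the three differences to be short. The split according to the size of a square function is in the spirit of the high/low method \cite{GMW}.

\begin{lem}\label{l:upper}
For all $Y,B\subset A$,
\[ \sum_{t\neq0}K_H(t)\,r_{Y-Y}(t)\,r_{2B-2B}(t)\lesssim N^3H+\Big(\frac{N^3E(B)\,\mathcal E_H(Y)}{H}\Big)^{1/2}. \]
\end{lem}

\begin{proof}
With convolution taken on $\R$, put
\[ F(\chi):=\frac1{H^3}\|f_{B,\chi}*f_{B,\chi}\|_{L^2(\R)}^2=\sum_t\frac{(K_H*K_H)(t)}{H}\,r_{2B-2B}(t)\chi(t). \]
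The weight $(K_H*K_H)/H$ lies in $[0,1]$ and is at least $1/6$ on $[-H,H]$. So $\int F\leq E(B)$, and the sum in the lemma is at most $6\int\Psi_YF$.

The function $f_{B,\chi}$ is supported on an interval of length $6N$. By Young's inequality, Cauchy--Schwarz and \eqref{e:fejer},
\[ 0\leq F\leq\frac{6N}{H}(\Psi_B+|B|)^2. \]
Where $\Psi_B\geq N$, we have $F\ll(N/H)\Psi_B^2$. By H\"older's inequality and Lemma \ref{l:L3}, this region contributes $\lesssim N^3H$ to $\int|\Psi_Y|F$.

Elsewhere $F\ll N^3/H$. By Cauchy--Schwarz, that region contributes
\[ \ll\|\Psi_Y\|_2\big(N^3E(B)/H\big)^{1/2}. \]
Finally, $\|\Psi_Y\|_2^2\leq\mathcal E_H(Y)$.
\end{proof}

The next count is modelled on Jarn\'ik's bound \cite{Jar} for lattice points on convex curves.

\begin{lem}\label{l:jarnik}
Let $j\in\Z$ and $H_1,H_2\geq1$. The number of index quadruples $(n,x,y,z)$ with
\[ a_n+a_z=a_x+a_y,\quad x+y-n-z=j,\quad 0<x-n\leq H_1,\quad 0<y-n\leq H_2 \]
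is $O(N(H_1H_2)^{1/3})$.
\end{lem}

\begin{proof}
By symmetry we need only count solutions with $x\leq y$. These satisfy $n<x\leq y<z$.

Fix $n$. If $\alpha,\beta\geq0$ are not both zero, then \eqref{e:mono} gives
\[ a_{z+\alpha+\beta}-a_z>(a_{x+\alpha}-a_x)+(a_{y+\beta}-a_y). \]
So the solutions with this $n$ can be listed with $x$ strictly increasing and $y$ strictly decreasing. The successor of $(x,y,z)$ in the list has the form $(x+\alpha,y-\beta,z+\alpha-\beta)$, where $\alpha,\beta\geq1$ and $x+\alpha\leq y-\beta$. Subtracting the two equations gives
\begin{equation}\label{e:succ}
(a_{x+\alpha}-a_x)+(a_z-a_{z+\alpha-\beta})=a_y-a_{y-\beta}.
\end{equation}
We must have $\beta>\alpha$, since otherwise \eqref{e:succ} equates $a_{x+\alpha}-a_x$ with a sum of $\alpha$ later gaps.

We claim that $(\alpha,\beta,y)$ determines the solution, including $n$. The two brackets on the left of \eqref{e:succ} increase strictly with $x$ and $z$ respectively. Two different solutions with the same $(\alpha,\beta,y)$ can therefore be labelled so that $x'=x+k$ and $z'=z-l$, with $k,l\geq1$. Then $n'=n+k+l$, and
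\[ (a_{n+k}-a_n)+(a_{n'}-a_{n'-l})=(a_{x+k}-a_x)+(a_z-a_{z-l}). \]
This contradicts \eqref{e:mono}, because $n<x$ and $n'<z$.

Put $T=(H_1H_2)^{1/3}$. For each $n$, at most $2T+1$ solutions have no successor, or have $\alpha>H_1/T$ or $\beta>H_2/T$. By the claim, there are at most $NH_1H_2/T^2=NT$ other solutions in all.
\end{proof}

\begin{lem}\label{l:mult}
Let $\Delta\geq1$, and let $D$ be a set of $t$ with $0<|t|\leq H$ and $r_{A-A}(t)\geq\Delta$. Then
\[ |D|\Delta^2\ll NH\,(NH/\Delta)^{1/3}. \]
\end{lem}

\begin{proof}
If $\Delta<8$, this follows from $|D|\leq2NH$. Otherwise we may assume by symmetry that $D\subset(0,H]$. List the representations $t=a_{n_i+h_i}-a_{n_i}$ of $t\in D$ with $n_i$ increasing. The $h_i$ are then strictly decreasing and at most $H$. So at least $\Delta/4$ values of $i$ satisfy
\[ n_{i+1}-n_i\leq4N/\Delta,\qquad 1\leq h_i-h_{i+1}\leq4H/\Delta. \]
Each gives a quadruple $(n_i,\,n_i+h_i,\,n_{i+1},\,n_{i+1}+h_{i+1})$ counted by Lemma \ref{l:jarnik}, with $j=h_i-h_{i+1}$, $H_1=H$ and $H_2=4N/\Delta$. Hence $|D|\Delta\ll(H/\Delta)N(NH/\Delta)^{1/3}$.
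\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sum}]
Put $n_0=\lfloor N/3\rfloor$. If $a_{2n_0+1}-a_{2n_0}>a_{n_0}-a_1$, then the sums $a_i+a_j$ with $i\leq n_0$ and $j>2n_0$ are distinct, and we are done. Otherwise the gaps between $a_{n_0}$ and $a_{2n_0}$ agree up to a factor $N$. Then $\gg N/\log N$ consecutive gaps agree up to a factor $2$. Passing to this part of $A$ and rescaling, we may assume that $A$ is normalised.

Put $\rho=N^2/|A+A|$. We must show that $\rho\lesssim N^{5/14}$, and may assume that $\rho\geq N^{1/3}$. Fix $0<\delta<1/10$ and take $N$ large in terms of $\delta$. For the rest of the proof, $\lesssim$ also absorbs factors $N^{C\delta}$ with $C$ absolute. This is harmless, as $\delta$ is arbitrary.

\smallskip\noindent\emph{Regularisation.}
We use an iterative refinement, as in \cite{RS}. Let
\[ \Omega=\{u:\ r_{A-A}(u)\geq N^{3/4}\}, \]
and note that $0\in\Omega$. Given $B\subset A$ with $|B|\gg N$, call $(x,z)\in B^2$ \emph{good} if
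\begin{enumerate}
\item[(i)] $r_{B+B}(x+z)\geq|B|^2/(200|A+A|)$, and
\item[(ii)] at most $N^\delta$ elements $u\in\Omega$ satisfy $x+u\in A$ and $z-u\in A$.
\end{enumerate}
At most $|B|^2/200$ pairs fail (i). By Theorem \ref{t:rich}, the number that fail (ii) is at most
\[ N^{-\delta}\sum_{u\in\Omega}r_{A-A}(u)^2\ll N^{2-\delta/2}. \]
Let $B^*$ be the set of $x\in B$ such that $(x,z)$ is good for at least $0.9|B|$ elements $z\in B$. Then $|B^*|\geq0.9|B|$.

Start from $A$ and iterate the map $B\mapsto B^*$. All the energies lie between $1$ and $N^3$. So within $\lceil3/\delta\rceil$ iterations we reach sets $B$ and $Y=B^*$ with $|B|\gg N$ and $E(Y)\geq N^{-\delta}E(B)$. Put $\tau=E(B)/N^2$. By Cauchy--Schwarz and Theorem \ref{t:KG},
\[ \rho\ll\tau\ll N^{1/2}. \]

Write $r=r_{Y-Y}$, and for $1\leq H\leq4N$ put
\[ e_H:=\frac{\mathcal E_H(Y)}{NH}\leq2H. \]
When $e_H>0$, pigeonholing gives a dyadic $\Delta_H$ such that the set
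\[ D_H:=\{t:\ 0<|t|\leq H,\ \Delta_H\leq r(t)<2\Delta_H\} \]
satisfies $\Delta_H^2\sum_{t\in D_H}K_H(t)\gtrsim NHe_H$. By \eqref{e:short}, $\Delta_H\leq H$.

For dyadic $h$, let
\[ P_h:=\{u\notin\Omega:\ N/h\leq r(u)<2N/h\}. \]
This set is empty unless $h>N^{1/4}$. We measure the effect of rich differences by
\[ w:=\max_{h\leq N/4}\ \frac1{Nh^2}\sum_{u\in P_h}S_{16h}(Y_u). \]

\smallskip\noindent\emph{The main inequality.}
We claim that whenever $1\leq H\leq4N$ and $e_H>0$,
\begin{equation}\label{e:main}
\rho^2e_H\lesssim N\Big(1+\frac{w\Delta_H}{e_H}\Big)\Big(1+\frac{\sqrt{\tau e_H}}{H}\Big).
\end{equation}

For $t\in D_H$, let $\Gamma_t$ be the set of $(x,z)\in Y_t\times Y$ such that $(x,z)$ and $(x+t,z)$ are both good. Then $|\Gamma_t|\geq0.7|B|r(t)$. Let $c(t)$ count the ordered pairs of elements of $\Gamma_t$ with the same sum $x+z$. By (i) and Cauchy--Schwarz,
\begin{equation}\label{e:lower}
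r_{2B-2B}(t)\gg\rho^2\,|\{x+z:(x,z)\in\Gamma_t\}|\gg\frac{\rho^2N^2\Delta_H^2}{c(t)}.
\end{equation}

Write two elements with the same sum as $(x,z)$ and $(x+u,z-u)$. Using (ii) for $u\in\Omega$, we get
\[ c(t)\leq N^{1+\delta}r(t)+\sum_{u\notin\Omega}r(u)\,|Y_t\cap(Y_t-u)|. \]
Let $\Sigma=\sum_{t\in D_H}K_H(t)$. Summing over $t$ gives
\[ \sum_{t\in D_H}K_H(t)c(t)\leq2N^{1+\delta}\Delta_H\Sigma+\sum_{u\notin\Omega}r(u)S_H(Y_u). \]

We split the last sum according to the classes $P_h$. If $16h>H$, then $r(u)\ll N/H$. By \eqref{e:EH}, these classes together contribute $O(N^2e_H)$. If $16h\leq H$, then Lemma \ref{l:close}(a) gives $S_H(Y_u)\ll(H/h)S_{16h}(Y_u)$, so $P_h$ contributes $O(N^2Hw)$.

Since $N\Delta_H\Sigma\gtrsim N^2He_H/\Delta_H\geq N^2e_H$, it follows that
\[ \sum_{t\in D_H}K_H(t)c(t)\lesssim N\Delta_H\Sigma\Big(1+\frac{w\Delta_H}{e_H}\Big). \]
By \eqref{e:lower} and Cauchy--Schwarz,
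\[ \sum_{t\in D_H}K_H(t)r(t)r_{2B-2B}(t)\gg\frac{\rho^2N^2\Delta_H^3\Sigma^2}{\sum_{t\in D_H}K_H(t)c(t)}\gtrsim\frac{\rho^2N^2He_H}{1+w\Delta_H/e_H}. \]
By Lemma \ref{l:upper}, the left side is $\lesssim N^3H+N^3\sqrt{\tau e_H}$. This proves \eqref{e:main}. We now apply it at two scales.

\smallskip\noindent\emph{The first scale.}
We claim that
\begin{equation}\label{e:w}
w\lesssim N^{-1/8}+(N\tau)^{1/2}\rho^{-2}.
\end{equation}
Suppose that $w>0$, and let $h$ attain the maximum defining $w$. Apply Proposition \ref{p:key} with both convex sets equal to $A$, with $P=P_h$ and $R_u=Y_u$, and with $N/h$ as the richness parameter. Together with \eqref{e:triv}, it shows that for $L\leq32h$ the number of $L$-steps is
\[ \lesssim\min(NL^2,\ Nh+Lh^4). \]
Lemma \ref{l:close}(b) then gives
\[ wh\lesssim\max_L\ \min\Big(L,\ \frac hL+\frac{h^4}N\Big)\leq h^{1/2}+\frac{h^4}N. \]
As $h>N^{1/4}$, either $w\lesssim N^{-1/8}$ or $h^3\gtrsim wN$.

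In the second case take $H=16h$. By \eqref{e:EH}, $e_H\gg wh$, and so $w\Delta_H/e_H\ll1$. Now \eqref{e:main} shows that
\[ \rho^2wh\lesssim N\qquad\text{or}\qquad\rho^4wh^3\lesssim N^2\tau. \]
Since $h^3\gtrsim wN$, these give $w\lesssim N^{1/2}\rho^{-3/2}$ and $w\lesssim(N\tau)^{1/2}\rho^{-2}$ respectively. As $\tau\gg\rho$, either one implies \eqref{e:w}.

\smallskip\noindent\emph{The second scale.}
We claim that some $H$ with $\tau\leq H\leq4N$ satisfies
\begin{equation}\label{e:scale}
e_H\gtrsim\tau,\qquad\Delta_H\lesssim N\tau^{-3/2}.
\end{equation}
We have $\mathcal E_{4N}(Y)\geq(E(Y)-N^2)/2\gtrsim N^2\tau$, so $e_{4N}\gtrsim\tau$. If $\Delta_{4N}<16N\tau^{-3/2}$, take $H=4N$.

Otherwise take $H=\tau^{3/2}$. For each $u\in D_{4N}$ we have $|Y_u|H\geq16N$, and Lemma \ref{l:close}(a) gives
\[ S_H(Y_u)\gg(H/N)S_{4N}(Y_u)\gg(H/N)r(u)^2. \]
Summing over these $u$ in \eqref{e:EH} shows that $e_H\gtrsim\tau$. Lemma \ref{l:mult}, applied to $D_H$, gives $e_H^3\lesssim NH/\Delta_H$. So $\Delta_H\lesssim NH\tau^{-3}=N\tau^{-3/2}$, and \eqref{e:scale} holds.

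For this $H$ the last factor in \eqref{e:main} is $O(1)$, because $\tau\leq H$ and $e_H\leq2H$. By \eqref{e:scale} and \eqref{e:w}, either $\rho^2\tau\lesssim N$ or
\[ \rho^2\tau^{7/2}\lesssim N^2w\lesssim N^{15/8}+N^{5/2}\tau^{1/2}\rho^{-2}. \]
Using $\tau\gg\rho$ once more, we conclude that
\[ \rho\lesssim\max\big(N^{1/3},\,N^{15/44},\,N^{5/14}\big)=N^{5/14}. \qedhere \]
\end{proof}

\begin{rmk}
Without the term $w\Delta_H/e_H$, inequality \eqref{e:main} would give $|A+A|\gtrsim N^{5/3}$. So $5/3$ is the limit of this argument, however well rich differences are controlled.
\end{rmk}

\end{document}
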